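\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\oW}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Two-plane tangent cones of semicalibrated currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a semicalibrated integral current of any dimension and
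codimension. We prove that if one tangent cone of $T$ at an interior
point is the sum of two planes meeting in codimension two, then it is
the only tangent cone there. In particular this holds for
coassociative and Cayley currents, for which such a cone is a limit of
non-planar calibrated cones.
\end{abstract}

\maketitle

\section{Introduction}

A central open question about minimal submanifolds is whether the
tangent cone at a singular point can depend on the sequence of
rescalings. For multiplicity one cones with smooth link it cannot, by
the work of Allard--Almgren~\cite{AA} and Simon~\cite{Si83}. Much less
is known when the link is singular, even for semicalibrated currents.
This class contains the special Lagrangian, associative, coassociative
and Cayley currents of Harvey--Lawson~\cite{HL}, with arbitrary
torsion allowed in the ambient structure. Here uniqueness at every
point is known in dimension two~\cite{Wh,PR,DSS}, and for
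pseudoholomorphic cycles by Bellettini~\cite{Be}. For general
$m$-dimensional semicalibrated currents it holds at
$\mathcal H^{m-2}$-almost every point, by
Minter--Parise--Skorobogatova--Spolaor~\cite{MPSS}, who extended
results of De Lellis--Minter--Skorobogatova~\cite{DMS} and
Krummel--Wickramasekera~\cite{KW} on area-minimizing currents.

The simplest calibrated cones with singular link consist of two planes
that meet in codimension two. They are not covered by the uniqueness
theorems for cylindrical cones of Simon~\cite{Si94} and
Sz\'ekelyhidi~\cite{Sz}, which concern hypersurfaces, or of
Collins--Li~\cite{CL}, where the cross-section has connected link and
dimension at least three. Recently Y.~Li~\cite{Li} proved uniqueness
for a class of cones that includes them, in the case of special
Lagrangians in $\CC^3$. We settle the question for these cones in all
dimensions and for all semicalibrations.

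\begin{thm}\label{thm:main}
Let $T$ be a semicalibrated integral $m$-current in a smooth
Riemannian manifold, without boundary near a point $p$. Suppose that
one tangent cone of $T$ at $p$ is $\bC=[P_1]+[P_2]$, where $P_1,P_2$
are oriented $m$-planes with $\dim(P_1\cap P_2)=m-2$. Then $\bC$ is
the unique tangent cone of $T$ at $p$.
\end{thm}

Nothing is assumed about the singular set of $T$ near $p$, or about
the deformations of $\bC$. The two main difficulties are already
visible for the coassociative cone
$\{z_1z_2=0\}\subset\CC^3\subset\RR^7$. First, it is a limit of the
calibrated cones $\{z_1z_2=\epsilon z_3^2\}$, so closeness to $\bC$
does not force decay towards a pair of planes. Second, the planes can
be tilted apart, remaining calibrated, until they meet only along a
line. Necks may then concentrate along that line.

A two-dimensional area-minimizing cone is a sum of planes that meet
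only at the origin. Theorem~\ref{thm:main} can therefore be restated
in terms of the top non-flat stratum of the singular set.

\begin{cor}
Let $p$ be an interior point of density less than three of a
semicalibrated integral $m$-current. If some tangent cone at $p$ has a
spine of dimension exactly $m-2$, then the tangent cone at $p$ is
unique.
\end{cor}

Our argument does not treat three or more planes, planes of higher
multiplicity, or area-minimizing currents that are not semicalibrated.

\subsection{Outline}
Instead of the distance from $T$ to a family of cones, we study its
distance $\xi$, at each scale, to the nearest $(m+2)$-plane. In such a
plane every calibrated current is complex, up to a Euclidean factor;
a quantitative version is given in Section~\ref{sec:prelim}. In
Section~\ref{sec:height} we deduce that the density excess $W$ is
bounded by $\xi^2$, up to the drop in density over a few scales. The
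proof uses the Hopf fibration, which also underlies the work of
Rivi\`ere--Tian~\cite{RT} and Bellettini~\cite{Be}, together with a
covering argument like that of Michael--Simon~\cite{MS}. This deals
with all the nearby complex cones at once.

If $\xi^2$ is much larger than the drop in density, then the height
over the $(m+2)$-plane separates the two sheets. This case is the
subject of Section~\ref{sec:sheets}. The main result,
Proposition~\ref{prop:gap}, says that the Rayleigh quotient of the
height then exceeds that of a linear function by a multiple of
$W^\beta$, where $\beta<1$. The sign comes from a pointwise inequality
on the Grassmannian, Lemma~\ref{lem:pointwise}; compare the trace
inequality of X.~Li--Wang~\cite{LW} for transverse planes.

In Section~\ref{sec:decay} we combine the two estimates by
differentiating a quantity comparable to $W+\xi^2$. The device of
adding a quadratic term to the area excess, and of treating separately
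the case in which an auxiliary function distinguishes the planes,
appears in the work of Lotay--Schulze--Sz\'ekelyhidi~\cite{LSS} on
Lagrangian mean curvature flow. There the function is the Lagrangian
angle.

\section{Preliminaries}\label{sec:prelim}

\subsection{Set-up}
An integral $m$-current $T$ is \emph{semicalibrated} if there is a
smooth $m$-form of comass at most one, not necessarily closed, which
equals one on almost every oriented tangent plane $\vec T$. We embed
the ambient manifold isometrically in $\RR^N$ near $p=0$, and extend
the form keeping the comass bound, as in \cite[Section 1]{DSS}. Taking
the product of $T$ with a Euclidean space multiplies all tangent cones
by the same factor, so we may assume that $m=2k\geq4$. After adding
coordinates, $N$ is even and $q=N-m-2>0$. We put
$$ n=m-1,\qquad \sigma=|S^{n}|,\qquad V_0=P_1+P_2,\qquad
\Sigma_0=P_1\cap P_2. $$

Let $\varphi$ be the value of the semicalibration at the origin. It is
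a constant calibration, and $1-\varphi(\vec T)\leq C|x|$. The varifold
of $T$ has bounded mean curvature, so the monotonicity formula, the
mean value inequality and Allard's theorem apply~\cite{Al,MS}. Tangent
cones are calibrated by $\varphi$, and the rescalings of $T$ converge
to them both as currents and as varifolds.

Write $\hat x=x/|x|$, $t=-\log|x|$ and $\mu=|x|^{-m}\|T\|$, and let
$T_s$ be the dilation of $T$ by $e^s$. For large $s$ we define
\begin{gather*}
W(s)=e^{-s}+\int_{t>s}|\hat x^\perp|^2\,d\mu,\\
D(s)=W(s-5)-W(s+5),\qquad \oW(s)=\int_{s-5}^{s+5}W.
\end{gather*}
These tend to zero as $s\to\infty$. We have $D\geq e^{-s}$, and
\begin{equation}\label{eq:W}
\oW'=-D,\qquad W(s-1)\leq\oW(s)\leq 10\big(W(s+5)+D(s)\big).
\end{equation}

Let $\mathbf d(T',T'')$ be the supremum of $(T'-T'')(\alpha)$ over
forms $\alpha$ supported in $\{1/2<|x|<2\}$ with
$|\alpha|,|d\alpha|\leq1$. Since
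$\frac{d}{ds}T_s(\alpha)=T_s(\iota_xd\alpha)$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:drift}
\mathbf d(T_{s_1},T_{s_2})\leq C\int_{s_1}^{s_2}\sqrt{D(s)}\,ds.
\end{equation}

\begin{definition}
A scale $s$ is \emph{$\eps$-close} if $s>1/\eps$ and
$\mathbf d(T_s,\bC)<\eps$.
\end{definition}

Along a sequence of $\eps$-close scales with $\eps\to0$ we have
$T_s\to\bC$, since every subsequential limit is a cone. The supports
then converge locally in the Hausdorff sense. Away from $\Sigma_0$ the
convergence is in $C^{1,1/2}$, with multiplicity one.

\subsection{Calibrations in codimension two}
We identify oriented planes with unit simple $m$-vectors. The function
$1-\varphi$ on the Grassmannian is smooth and nonnegative. Hence its
gradient is bounded by $C\sqrt{1-\varphi}$, and $\sqrt{1-\varphi}$ is
Lipschitz. We use this for other constant calibrations too. For an
$(m+2)$-plane $V$, let $w_V$ be the orthogonal projection onto
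$V^\perp$.

\begin{lemma}\label{lem:complex}
For $V$ near $V_0$ there are orthogonal complex structures $J_V$ on
$\RR^N$, which preserve $V$ and depend smoothly on $V$, such that
every oriented $m$-plane $L$ satisfies
$$ \dist(L,\cG_V)^2\leq C\big(1-\varphi(L)+\|w_V|_L\|^2\big). $$
Here $\cG_V$ is the manifold of complex hyperplanes in $V$, all with
the complex orientation or all with the opposite one.
\end{lemma}

\begin{proof}
We may assume that $\|w_V|_L\|$ is small. Projecting to $V$, and using
that $\sqrt{1-\varphi}$ is Lipschitz, we reduce to the case
$L\subset V$. Orient $V$. If $e,f$ is an oriented orthonormal basis of
the normal plane of $L$ in $V$, then $\varphi(L)=\langle Ae,f\rangle$
for a skew map $A=A_V$ of norm at most one. So
$$ 2(1-\varphi(L))=|Ae-f|^2+1-|Ae|^2. $$
Let $V^+$ be the spectral subspace of $-A^2$ for the eigenvalues that
tend to $1$ as $V\to V_0$. Set $J_V=A(-A^2)^{-1/2}$ on $V^+$, and
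extend it smoothly to the even-dimensional spaces $V\ominus V^+$ and
$V^\perp$. The other eigenvalues stay away from $1$, so
$|J_Ve-Ae|^2\leq C(1-|Ae|^2)$. Thus
$|J_Ve-f|^2\leq C(1-\varphi(L))$.
\end{proof}

In particular $P_1,P_2\in\cG_{V_0}$.

\subsection{Slices}
For almost every $t$, let $Z_t$ be the slice of $T_t$ by the unit
sphere. It is an integral $n$-cycle. On it we write
$L=x\wedge\vec Z_t$, and we put
$$ \delta_t=e^{-t}+\int_{Z_t}(1-\varphi(L)). $$
Integrals of functions over $Z_t$ are with respect to $\|Z_t\|$. Since
$|L-\vec T|\leq C|\hat x^\perp|$, the coarea formula gives the first
statement below. The second follows from Stokes' theorem and the
monotonicity formula:
\begin{equation}\label{eq:slice}
\int_{s-2}^{s+2}\delta_t\,dt\leq CD(s),\qquad
Z_t(\iota_x\varphi)=2\sigma+mW(t)+O(e^{-t}).
\end{equation}
Also $0\leq\bM(Z_t)-Z_t(\iota_x\varphi)\leq\delta_t$. For Lipschitz
functions we define
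$$ Q_t(f,g)=\int_{Z_t}\big(\nabla f\cdot\nabla g-nfg\big), $$
summing over components if they are vector-valued.

\begin{lemma}\label{lem:slice}
Let $Z=Z_t$ with $\delta=\delta_t\leq1$, and let $f$ be Lipschitz.
\begin{enumerate}
\item If $\ell(x)=\langle e,x\rangle$, then
$|Q_t(f,\ell)|\leq C|e|\sqrt\delta\,\|f\|_{H^1(Z)}$.
\item For every Borel set $U$,
$$ \int_{Z\cap U}f^2\leq C\|Z\|(U)^{2/n}\|f\|_{H^1(Z)}^2
+C\delta\|f\|_{L^\infty(Z)}^2. $$
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $Z$ to $d(f\iota_e\iota_x\varphi)$ gives
$Z(df\wedge\iota_e\iota_x\varphi)=nZ(f\iota_e\varphi)$. Split $e$ into
its parts tangent and normal to $L$. The tangent part contributes
$\varphi(L)\nabla f\cdot\nabla\ell$ and $n\varphi(L)f\ell$ to the two
integrands. The normal part contributes multiples of the gradient of
$\varphi$ at $L$. This proves (1).

For (2) assume $f\geq0$. Let $Z'=Z\llcorner\{f>\lambda\}$ have mass
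$\nu(\lambda)$. The isoperimetric inequality gives $S$ in the unit
ball with $\partial S=\partial Z'$ and
$\bM(S)\leq C\bM(\partial Z')^{n/(n-1)}$. Filling the cycle $Z'-S$ as
well, we get
$$ \nu\leq\delta+Z'(\iota_x\varphi)
\leq\delta+\bM(S)+C(\nu+\bM(S))^{1+1/n}. $$
Hence $\nu\leq C\bM(\partial Z')^{n/(n-1)}$ if
$4\delta\leq\nu\leq\nu_0$, for a small constant $\nu_0$. Put
$\lambda_0=\nu_0^{-1/2}\|f\|_{L^2}$ and
$\lambda_1=\inf\{\lambda\geq0:\nu(\lambda)\leq4\delta\}$. By the usual
coarea argument, $\tilde f=(\min(f,\lambda_1)-\lambda_0)_+$ satisfies
$\|\tilde f\|_{L^{2n/(n-2)}}\leq C\|\nabla f\|_{L^2}$. Outside a set
of mass $4\delta$ we have $f\leq\lambda_0+\tilde f$, and (2) follows
from H\"older's inequality.
\end{proof}

\section{Distance to $(m+2)$-planes}\label{sec:height}

\subsection{Height and its derivative}
Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\geq0$ and $\int\eta=1$.

\begin{definition}
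For an $(m+2)$-plane $V$ write $w=w_V$ and $\hat w=w(\hat x)$, and let
$$ g_V(s)=\int\eta(t-s)|\hat w|^2\,d\mu,\qquad h_V=mg_V-g_V'. $$
We set $\xi(s)^2=\min_Vg_V(s)$ and $h(s)=\min_Vh_V(s)$.
\end{definition}

\begin{lemma}\label{lem:height}
For all $V$ and all large $s$ the following hold.
\begin{enumerate}
\item $|h_V-mg_V|\leq g_V+C\min(D,\oW)$.
\item $\displaystyle |h_V'|+\sup_{|t-s|<2}|\hat w|^2
+\int_{|t-s|<2}|\nabla w|^2d\mu\leq C(g_V+D)$, where the supremum is
over the support of $T$.
\item $\displaystyle\int\eta(t-s)Q_t(w,w)\,dt\leq-\tfrac12h_V'+CD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=W(s-1)-W(s+1)\leq\min(D,\oW)$. For
$\zeta\in C_c^\infty(-1,1)$, evaluated at $t-s$, the first variation
formula with the vector field $\zeta|x|^{-m}|\hat w|^2x$ gives
\begin{equation}\label{eq:radial}
-\int\zeta'|\hat w|^2d\mu
=2\int\zeta\,\hat w\cdot w(\hat x^\perp)\,d\mu+O(d).
\end{equation}
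Taking $\zeta=\eta$ we find $|g_V'|\leq g_V+Cd$, which is (1). By
Gronwall's inequality $g_V(s')\leq C(g_V(s)+D(s))$ for $|s'-s|\leq4$.
This bounds the integral of $|\hat w|^2$ over $\{|t-s|<3\}$. As
$\Delta w$ is bounded on $T$, (2) follows from the mean value and
Caccioppoli inequalities.

Next use the vector field $\eta|x|^{-m}w$, and then \eqref{eq:radial}
with $\zeta=m\eta+\eta'$. We obtain
$$ \int\eta|\nabla w|^2d\mu
=\int(m\eta+\eta')\,\hat w\cdot w(\hat x^\top)\,d\mu+O(d)
=h_V-\tfrac12h_V'+O(d). $$
If $\nabla^Z$ denotes the gradient along the slices, then
$$ |\nabla w|^2\geq|\nabla^Zw|^2+|w(\hat x^\top)|^2
\geq|\nabla^Zw|^2+|\hat w|^2-2\hat w\cdot w(\hat x^\perp). $$
Using \eqref{eq:radial} once more,
$\int\eta|\nabla^Zw|^2d\mu\leq ng_V-\frac12h_V'+Cd$. The coarea factor
$|\hat x^\top|$ differs from $1$ by at most $|\hat x^\perp|^2$, so
this is (3).
\end{proof}

\subsection{Excess and height}

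\begin{prop}\label{prop:excess}
If $s$ is $\eps$-close and $\eps$ is sufficiently small, then
$$ \oW(s)\leq C\big(\xi(s)^2+D(s)\big). $$
\end{prop}

\begin{proof}
Let $K=\xi^2+D$, which tends to zero with $\eps$. Let $V$ realize
$\xi$. It is close to $V_0$, so $J=J_V$ is defined. By
Lemmas~\ref{lem:complex} and \ref{lem:height},
\begin{equation}\label{eq:kahler}
\int_{|t-s|<2}\big(\dist(\vec T,\cG_V)^2+|\hat x^\perp|^2\big)d\mu
\leq CK.
\end{equation}
The integrand bounds a multiple of $\kappa^2$, where
$\kappa=|(J\hat x)^\perp|$. Let $\pi$ be the Hopf map of $J$, and let
$F(x)=(\pi(\hat x),t)\in\CC\mathbb P^{N/2-1}\times\RR$. Since $dF$
annihilates $Jx$, the current $Y=F_\#T$ satisfies
$\|Y\|\leq CF_\#(\kappa\mu)$. The preimage of a ball $B_\rho$ is
covered by $C/\rho$ balls of radius $C\rho e^{-s}$, so its
$\mu$-measure is at most $C\rho^{m-1}$. Therefore
\begin{equation}\label{eq:Y}
\|Y\|(B_\rho)^2\leq C\rho^{m-1}\int_{F^{-1}(B_\rho)}\kappa^2d\mu.
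\end{equation}

The mass of $Y$ in $\{|t-s|<2\}$ is at most $C\sqrt K$. We use the
Federer--Fleming isoperimetric inequality~\cite{FF}: in a compact
manifold, an integral $l$-cycle of small mass $M$ bounds an integral
current of mass at most $CM^{(l+1)/l}$. Cut $Y$ along two slices of
small mass, one in each component of $\{3/2<|t-s|<2\}$, and cap them
off. We get a cycle $Y'$ of small mass that equals $Y$ in
$\{|t-s|<3/2\}$. Let $S$ be an integral current of least mass with
$\partial S=Y'$. Its mass is small too. We claim that
\begin{equation}\label{eq:S}
\|S\|(\{|t-s|<1\})\leq CK.
\end{equation}

Fix a point of this region at which $S$ has density at least one, and
let $f(\rho)$ be the mass of $S$ in the ball of radius $\rho$ around
it. Minimality and the isoperimetric inequality give, for almost all
small $\rho$,
$$ f(\rho)^{m/(m+1)}\leq C\big(f'(\rho)+\|Y\|(B_\rho)\big). $$
For a small constant $\theta$, let $\rho_*>0$ be the largest radius
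with $f(\rho_*)\geq\theta\rho_*^{m+1}$. It tends to zero with $K$.
There is a radius $\rho\in(\rho_*,2\rho_*)$, at which the last
inequality holds, with $f'(\rho)\leq2^{m+1}\theta\rho_*^m$. For small
$\theta$ it follows that $\|Y\|(B_{2\rho_*})\geq c\rho_*^m$. By
\eqref{eq:Y},
$$ f(10\rho_*)\leq C\rho_*^{m+1}
\leq C\int_{F^{-1}(B_{2\rho_*})}\kappa^2d\mu. $$
Now \eqref{eq:S} follows from Vitali's covering lemma and
\eqref{eq:kahler}.

Let $\omega$ be the K\"ahler form of $J$, and let
$\Omega=\pm\omega^k/k!$ equal one on $\cG_V$. By \eqref{eq:slice},
\eqref{eq:kahler} and \eqref{eq:S} there is $t\in(s-1,s+1)$ such that
$\pi_\#Z_t$ bounds an integral current $S_t$, with
$$ \bM(S_t)+\delta_t+\int_{Z_t}(1-\Omega(L))\leq CK. $$
Write $Z_t=\partial U$ in the sphere. There $\omega$ is the pullback
of the Fubini--Study form $\omega_{FS}$, so
$Z_t(\iota_x\Omega)=\pm(\pi_\#U)(m\omega_{FS}^k/k!)$. The periods of
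$m\omega_{FS}^k/k!$ lie in $\sigma\mathbb Z$, and $\pi_\#U-S_t$ is an
integral cycle. Hence $Z_t(\iota_x\Omega)$ is within $CK$ of
$\sigma\mathbb Z$. Both this number and $Z_t(\iota_x\varphi)$ are
within $CK$ of $\bM(Z_t)$. As $W(t)$ is small, \eqref{eq:slice} gives
$W(t)\leq CK$. We conclude using \eqref{eq:W}.
\end{proof}

\section{Separation of the sheets}\label{sec:sheets}

Let $\beta=10n/(10n+1)$. This section is devoted to the following
estimate.

\begin{prop}\label{prop:gap}
There is an $\eps>0$ with the following property. Suppose that $s$ is
$\eps$-close, that $D(s)\leq\eps\xi^2$ where $\xi=\xi(s)$, and that
$V$ realizes $h(s)$. If $|t-s|<1$ and $\delta_t\leq\eps\xi^2$, then
$$ \eps W(t)^\beta\leq\xi^{-2}Q_t(w_V,w_V)
+\eps^{-1}\big(\xi^{-2}\delta_t+\sqrt{\delta_t}\big). $$
\end{prop}

Arguing by contradiction, it is enough to consider a sequence of such
data with $\eps\to0$, and to prove the inequality with some fixed
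constants along a subsequence. We suppress the index, and write
$Z,Q,\delta$ for $Z_t,Q_t,\delta_t$. In this section constants may
depend on the sequence, statements are meant for large index, and
integrals are over $Z$ unless indicated otherwise.

\subsection{The comparison planes}
By Lemma~\ref{lem:height}(1) we have $g_V\leq C\xi^2\to0$, so
$V\to V_0$. After rotations tending to the identity, which we apply to
$\varphi$ too, we may assume $V=V_0$. Put $a=w_V/\xi$. By
Lemma~\ref{lem:height}(2), $a$ is uniformly bounded on
$T_s\cap\{e^{-2}<|x|<e^2\}$. There $\Delta a\to0$ uniformly, and
$a-x\cdot\nabla a=w_V(x^\perp)/\xi\to0$ in $L^2$. So away from
$\Sigma_0$ a subsequence converges in $C^1$ to a harmonic function on
each $P_i$, homogeneous of degree one. Being bounded, this function
extends harmonically across $\Sigma_0$. It is therefore a linear map
$\ell_i^\infty:P_i\to V^\perp$.

The maps $\ell_1^\infty,\ell_2^\infty$ differ on $\Sigma_0$. Otherwise
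they would be restrictions of one linear map $\ell^\infty$ on $V$. The
graph $V'$ of $\xi\ell^\infty$ would then have $g_{V'}=o(\xi^2)$,
contrary to the definition of $\xi$.

Since $\bM(Z)\to2\sigma$, no mass of $Z$ concentrates at $\Sigma_0$.
Lemma~\ref{lem:slice}(1) gives $|Q(a,a)|\leq o(1)\|a\|_{H^1}$. So
$\|a\|_{H^1}$ is bounded and $Q(a,a)\to0$. As linear functions on a
great sphere also have $Q=0$, no energy of $a$ concentrates at
$\Sigma_0$.

Let $p_i$ and $p_i^\perp$ be the orthogonal projections to $P_i$ and
to its normal plane in $V$. For linear maps $\Lambda_i,\ell_i$ set
$$ u_i=p_i^\perp-\Lambda_ip_i,\qquad v_i=(u_i,\,a-\ell_ip_i),\qquad
\varrho=\min(|v_1|,|v_2|),\qquad\cD=\int\varrho^2. $$
We choose $(\Lambda_i,\ell_i)$ to minimize $\cD$ in a small fixed
closed ball around $(0,\ell_i^\infty)$. The minimizers converge to the
centre. Partition $Z$ into sets $F_i$ on which $\varrho=|v_i|$. Our
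choice also minimizes $\sum_i\int_{F_i}|v_i|^2$ with the $F_i$ held
fixed, so
\begin{equation}\label{eq:orth}
\int_{F_i}v_i\otimes p_i=0.
\end{equation}
Let $\Pi_i=\{v_i=0\}$, oriented as a graph over $P_i$, and let $S_i$
be its unit sphere.

We need a second partition, by tangent planes. Let $E_1$ be the set
where $|L-P_1|\leq|L-P_2|$, and let $E_2$ be its complement. On $E_i$
put $\tau=\|dv_i|_L\|$. There $|v_i|\leq\tau$, because $x\in L$. Also
$|L-\Pi_i|\leq C\tau$, because $L$ stays away from $-P_i$ on $E_i$.
Define
$$ \cE=\int\tau^2+\xi^{-2}\delta+\sqrt\delta. $$
Then $\cD\leq\cE$ and $\delta\leq\cE^2$. By the absence of
concentration, $\cE\to0$.

The planes $\{u_i=0\}\subset V$ meet in an $(m-2)$-plane $\Sigma$.
There are unique linear maps $\ell,y:V\to V^\perp$, with $y=0$ on
$V\ominus\Sigma$, such that
$$ b_1=a-\ell-y\quad\text{and}\quad b_2=a-\ell+y $$
vanish on $\Pi_1$ and $\Pi_2$ respectively. The limit of $y$ is
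nonzero. We fix an orthonormal basis of $V^\perp$ in which none of its
$q$ components vanishes. For each $j$ we map $\RR^N$ to $V\times\RR$
by the projection to $V$ and the function $a_j$, and we pull back
forms by this map. The components of
$$ v_i^j=\big(u_i,\,(a-\ell_ip_i)_j\big),\qquad i=1,2, $$
are six linear functions on $V\times\RR$. By the choice of basis they
remain independent in the limit. We complete them to coordinates by
$m-3$ fixed linear functions $x_0$.

A form on $V\times\RR$ contains $da_j$ at most once. This has the
following consequence.
\begin{itemize}
\item[($*$)] A form on $V\times\RR$ with bounded coefficients takes
values $O(1+\tau)$ on $L$ or $\vec Z$. On $E_i$ the values are
$O(\tau)$ if the form has a factor from $dv_i^j$, and $O(\tau^2)$ if
it has two such factors.
\end{itemize}

\subsection{The exceptional set}
Put $r=\cE^{2/5}$, and let $c_0>0$ be a small constant. Let $\cN$ be
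the union of $\{\tau\geq c_0\}$ and of the sets
$$ E_i\cap\big\{|v_i^j|+r\geq|v_{3-i}^j|/(10q)\big\},
\qquad i=1,2,\quad j=1,\dots,q. $$
On $E_i\setminus\cN$ we have $|v_i|+r<|v_{3-i}|/10$. In particular the
two partitions agree outside $\cN$.

\begin{lemma}\label{lem:N}
We have
$$ \int_\cN(1+\tau)^2\leq C\cE,\qquad\|\varrho\|_{H^1}^2\leq C\cE,
\qquad\int_\cN\varrho\,(1+\tau)\leq C\cE^{1+1/n}. $$
\end{lemma}

\begin{proof}
Fix $j$, and write $x_1=v_2^j$ and $x_2=v_1^j$. Let $\mathrm{vol}$ be
the product of all the differentials $dx_1$ and $dx_0$, with the sign
for which $\mathrm{vol}(\Pi_1)\geq c>0$. Define
$$ \vartheta=\iota_{x_1\cdot\partial_{x_1}}\mathrm{vol},\qquad
G=\Big(\frac{|x_2|^2+r^2}{|x_1|^2+|x_2|^2+r^2}\Big)^{5/4}. $$
Then
$$ d(G\vartheta)=(3G+x_1\cdot\partial_{x_1}G)\,\mathrm{vol}
+\partial_{x_2}G\cdot dx_2\wedge\vartheta. $$
The first coefficient lies between $G/2$ and $3G$. Moreover
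$|x_1||\partial_{x_2}G|\leq C\sqrt G$ and $|x\cdot DG|\leq CG$. Since
$\partial Z=0$, Cartan's formula for the vector field $x$ gives
$$ \int\Big[d(G\vartheta)(L)-(mG+x\cdot DG)\,\vartheta(\vec Z)\Big]=0.$$

On $E_2$ the integrand is $O(\tau^2)$ by ($*$), since each term has
two factors $dx_1$. On $E_1$ it is at least
$cG-C\sqrt G\,\tau-CG|x_1|$. Where $|x_1|$ is small, the last term is
absorbed by the first. Elsewhere on $E_1$ we have
$G\leq C(|x_2|+r)^{5/2}\leq C(\tau^2+\cE)$. It follows that
$\int_{E_1}G\leq C\cE$. Together with the same bound for $E_2$, this
shows that $\cN$ has mass at most $C\cE$, which is the first estimate.

Outside $\cN$ we have $\varrho+|\nabla\varrho|\leq2\tau$, and on $\cN$
we have $\varrho+|\nabla\varrho|\leq C(1+\tau)$. This gives the second
estimate. Lemma~\ref{lem:slice}(2) now implies
$\int_\cN\varrho^2\leq C\cE^{1+2/n}$, and the third follows.
\end{proof}

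\subsection{Distance and tilt}
Next we show that the distance to the planes is small compared with
the tilt.

\begin{lemma}\label{lem:dist}
For each $\eps'>0$ we eventually have
$\cD\leq\eps'\cE+C_{\eps'}\xi^{-2}\delta$. In addition, for $i=1,2$,
\begin{equation}\label{eq:dist}
\int_{F_i}\dist(x,\Pi_i)^2+\big(1-\varphi(\Pi_i)\big)
\leq C\cE^{1+1/(5n)}.
\end{equation}
\end{lemma}

\begin{proof}
We take $i=1$. Let $f$ be a component of $v_1$. It is a linear
function, bounded on $Z$, and we denote its Euclidean norm by $M_f$.
So $M_f\leq C$ for components of $u_1$, and $M_f\leq C/\xi$ for the
others. We first show that
\begin{equation}\label{eq:L1}
\int_{F_1}|f|\leq C\big(\cE^{3/5}+M_f\sqrt\delta\big).
\end{equation}

Let $\chi=\min\big(1,(|v_2|-|v_1|)_+/r\big)$. Outside $\cN$ this is
the characteristic function of $E_1$. By Lemma~\ref{lem:N},
\begin{equation}\label{eq:chi}
\int|\nabla\chi|(1+\tau)\leq C\cE^{3/5},\qquad
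\int|\nabla\chi|^2\leq C.
\end{equation}
By the convergence away from $\Sigma_0$, the support of $\chi$ in $Z$
is close to $S_1$. So the nearest point projection $\pi$ to $S_1$ is
defined on it. Let $\bar f$ be the density on $S_1$ of the current
$\pi_\#(Z\llcorner\chi f)$. For smooth $\psi$ on $S_1$, Stokes'
theorem gives
$$ \int_{S_1}\bar f\,(\Delta+n)\psi
=-Z\big(d(\chi f)\wedge\pi^*(*d\psi)\big)
+nZ\big(\chi f\,\pi^*(*\psi)\big). $$
On $E_1\setminus\cN$ the map $d\pi$ is within $C\tau$ of an oriented
isometry, and $|f|+|\nabla f|\leq2\tau$. Using \eqref{eq:chi} on
$\cN$, the right side is
$-Q(\chi\,\psi\circ\pi,f)+O(\cE^{3/5})\|\psi\|_{C^1}$. Thus by
Lemma~\ref{lem:slice}(1),
$$ \Big|\int_{S_1}\bar f\,(\Delta+n)\psi\Big|
\leq C\big(\cE^{3/5}+M_f\sqrt\delta\big)\|\psi\|_{C^1}. $$
By \eqref{eq:orth} the integrals of $\bar f$ against the coordinate
functions are $O(\cE)$. Every smooth function orthogonal to these has
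the form $(\Delta+n)\psi$, with $\|\psi\|_{C^1}$ controlled by its
supremum. By duality, $\|\bar f\|_{L^1}$ is bounded by the right side
of \eqref{eq:L1}.

It remains to exclude cancellation in $\bar f$. Let $\theta$ be the
density of $\pi_\#(Z\llcorner\chi)$. Its mean $\bar\theta$ tends to
$1$, and its total variation is at most $C\cE^{3/5}$ by
\eqref{eq:chi}. Let $\theta_0$ count the preimages in
$E_1\setminus\cN$, with multiplicity. Then
$\|\theta-\theta_0\|_{L^1}\leq C\cE$, so the Poincar\'e inequality
gives $\|\theta_0-\bar\theta\|_{L^1}\leq C\cE^{3/5}$. Hence the part
of $E_1\setminus\cN$ over $\{\theta_0\geq2\}$ has mass at most
$C\cE^{3/5}$. On the rest of $E_1\setminus\cN$ the map $\pi$ is
injective, and $\cN$ contributes $O(\cE)$ to $\bar f$ in $L^1$. This
proves \eqref{eq:L1}.

Let $I=\int_{F_1}|f|$ and $\lambda\geq1$. The subset of $F_1$ where
$|f|>\lambda I$ has mass at most $1/\lambda$, and $|f|\leq\varrho$ on
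$F_1$. Applying Lemma~\ref{lem:slice}(2) to $\varrho$ we get
$$ \int_{F_1}f^2\leq\lambda I^2+C\lambda^{-2/n}\cE+C\delta. $$
A large fixed $\lambda$ gives the estimate for $\cD$. The same
inequality holds for $\xi f$. The Euclidean distance to $\Pi_1$ is
comparable to $|u_1|+\xi|a-\ell_1p_1|$, and for the components of
these functions $I\leq C\cE^{3/5}$. The choice $\lambda=\cE^{-1/10}$
then bounds the first term in \eqref{eq:dist}.

Finally, let $\zeta$ be a fixed cutoff function near a point of
$P_1\cap S^{N-1}$ outside $\Sigma_0$. Apply Lemma~\ref{lem:slice}(1)
to $Q(\zeta^2f,f)$, for the linear functions $f$ of unit norm that
vanish on $\Pi_1$. We get
$\int\zeta^2|L-\Pi_1|^2\leq C\int_{F_1}\dist(x,\Pi_1)^2+C\delta$.
Since $1-\varphi(\Pi_1)\leq2(1-\varphi(L))+C|L-\Pi_1|^2$, this bounds
the second term.
\end{proof}

\subsection{Integrals of constant forms}

\begin{lemma}\label{lem:forms}
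\begin{enumerate}
\item We have $W(t)^\beta\leq C\cE$.
\item If $\alpha$ is a constant $m$-form on one of the spaces
$V\times\RR$, with bounded coefficients and
$\alpha(\Pi_1)=\alpha(\Pi_2)=0$, then
$$ \Big|\int\alpha(L)\Big|\leq C\sqrt{\cD\cE}+C\cE^{1+1/n}. $$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_ix$ be the point of $\Pi_i$ with the same $p_i$ as $x$. Let
$R_i'x$ be the point of $\Pi_i$ lying over the orthogonal projection
of $x$ to $\Sigma$. Let $R(\lambda)$ be the piecewise linear path of
linear maps that takes the values $R_1,R_1',R_2',R_2$ at
$\lambda=\frac15,\frac25,\frac35,\frac45$, and is constant outside
$[\frac15,\frac45]$. Define
$$ \cR(x)=R\Big(\frac{|v_1|}{|v_1|+|v_2|}\Big)x. $$
We have $|R(\lambda)x-x|\leq C(|v_1|+|v_2|)$, even if the components
in $V^\perp$ are measured by $a$. So $\cR$ is Lipschitz, and
$|\cR(x)-x|\leq C\varrho$. It equals $R_i$ near $E_i\setminus\cN$. Its
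image lies in the union of $\Pi_1$, $\Pi_2$ and a cone of dimension at
most $m-1$. We use the linear homotopy from the identity to $\cR$.

To prove (1), let $\vartheta=|x|^{-m}\iota_x\varphi$. This is the
pullback of $\iota_x\varphi$ under radial projection to the sphere.
The Euclidean displacement $|\cR(x)-x|$ tends to zero uniformly on
$Z$, so the homotopy stays away from the origin. The radial projection
of $\cR_\#Z$ is an integral $n$-cycle carried by $S_1\cup S_2$, and
$\dim(S_1\cap S_2)\leq n-2$. By the constancy theorem and the
convergence away from $\Sigma_0$, it is $[S_1]+[S_2]$. Hence
$\cR_\#Z(\vartheta)\leq2\sigma$.

The derivative of $\cR$ along $Z$ is a bounded map plus a map of rank
one and norm $O(1+\tau)$. So the integral of $d\vartheta$ over the
part of the homotopy coming from $\cN$ is at most
$C\int_\cN\varrho(1+\tau)$. At a point of $S_i$, for any vector $e$,
$$ d\vartheta(e\wedge\vec S_i)=m\varphi(e^\perp\wedge\vec S_i)
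=O\big(|e|\sqrt{1-\varphi(\Pi_i)}\big), $$
where $e^\perp$ is the component normal to $\Pi_i$. So on
$E_i\setminus\cN$ the integrand is at most
$C\dist(x,\Pi_i)(\tau+\sqrt\cE)$. Lemmas~\ref{lem:N} and
\ref{lem:dist} give
$Z(\iota_x\varphi)-2\sigma\leq C\cE^{1+1/(10n)}$. Since
$e^{-t}\leq\cE^2$, (1) follows from \eqref{eq:slice}.

To prove (2), make the same construction in $V\times\RR$, with $v_i^j$
in place of $v_i$. This map is uniformly Lipschitz, and it also moves
points by at most $C\varrho$. The form $\iota_x\alpha$ vanishes on its
image: on the planes by hypothesis, and on the cone because $x$ is
tangent to it. So $\int\alpha(L)=Z(\iota_x\alpha)$ is, up to sign, the
integral of $m\alpha$ over the homotopy. By ($*$), the contribution of
$\cN$ is at most $C\int_\cN\varrho(1+\tau)$. On $E_i\setminus\cN$ the
integrand is
$$ m\alpha\big((x-R_ix)\wedge\vec S_i\big)+O(\varrho\tau), $$
with $\vec S_i$ evaluated at the nearest point of $S_i$. The tangent
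$n$-vector of a great sphere is a linear function of the point. So, up
to $O(\varrho^2)$, the first term is bilinear in $v_i$ and $p_i$. By
\eqref{eq:orth}, its integral over $E_i\setminus\cN$ is at most
$C\cD+C\int_\cN\varrho$ in absolute value. Lemma~\ref{lem:N} now gives
(2).
\end{proof}

\subsection{A pointwise inequality}
We write $\nabla^L$ for the gradient along $L$.

\begin{lemma}\label{lem:pointwise}
There are forms $\alpha_1,\dots,\alpha_q$ as in
Lemma~\ref{lem:forms}(2) such that the function
$\Psi(L)=\sum_j\big(\nabla^Lb_{1j}\cdot\nabla^Lb_{2j}-\alpha_j(L)\big)$
satisfies
$$ \Psi(L)\geq c\tau^2-C\big(1-\varphi(L)\big)
-C\sum_i\big(1-\varphi(\Pi_i)\big). $$
\end{lemma}

\begin{proof}
We describe a plane $L$ that projects injectively to $V$ by its image
$L'$ and the gradients $A_j\in L'$ of the functions $(a-\ell)_j$.
Since $\xi\to0$, in these variables
$\nabla^Lb_{1j}\cdot\nabla^Lb_{2j}$ converges smoothly on compact sets
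to $|A_j|^2-|\nabla^{L'}y_j|^2$. We first work in the limit, with $j$
fixed and omitted. We identify $y$ with a nonzero vector in
$\Sigma_0$, so the two planes are $(L',A)=(P_1,y)$ and $(P_2,-y)$.

Let $e\wedge f$ be the oriented unit normal bivector of $L'$ in $V$.
We regard a $2$-form on $V$ as a function of $L'$ by evaluating it on
$e\wedge f$. By Hodge duality this function is an $m$-form on $V$. Let
$\psi_0$ be the K\"ahler form of $V\ominus\Sigma_0\cong\CC^2$. Suitable
primitive real $(1,1)$-forms $\psi_1,\psi_2,\psi_3$ identify the
complex lines in this space with the unit sphere in $\RR^3$. We can
choose them so that the normal lines of $P_1,P_2$ are $(c_1,c_2,0)$
and $(-c_1,c_2,0)$, where $c_1>0$. Put
$$ \psi=c_1^{-1}\psi_1,\qquad
\psi'=\psi_0-2c_1^{-2}c_2(\psi_2-c_2\psi_0). $$
On this sphere
\begin{equation}\label{eq:sphere}
\psi'-\psi^2=c_1^{-2}\big((\psi_2-c_2)^2+\psi_3^2\big).
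\end{equation}
The right side vanishes only at the two given points, and it has
nondegenerate minima there.

Let $X\in L'$ be the vector dual to $(dy\wedge\psi)(\,\cdot\,,e,f)$.
Then $\langle A,X\rangle$ is the value of a constant $m$-form on
$V\times\RR$. We have $X=\psi y+X'$, where $X'\perp\Sigma_0$ and
$|X'|\leq C(|e_0|+|f_0|)$, with $e_0,f_0$ the components in
$\Sigma_0$. In particular $X=y$ at $P_1$ and $X=-y$ at $P_2$. Let
$\omega_0$ be the K\"ahler form of $\Sigma_0$. For a large constant
$K$ set
$$ H=|y|^2(\psi'+\psi_0)+K\omega_0,\qquad
\alpha^\infty=2\langle A,X\rangle-H. $$
The function $\Psi^\infty=|A|^2-|\nabla^{L'}y|^2-\alpha^\infty$ can be
written as
\begin{equation}\label{eq:Psi}
\Psi^\infty=|A-X|^2+|y|^2(\psi'-\psi^2+\psi_0-1)+K\omega_0
+O(|e_0|^2+|f_0|^2),
\end{equation}
where the last term does not depend on $K$.

If $L'\in\cG_V$, then $\omega_0=|e_0|^2=|f_0|^2=1-\psi_0$, and
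$(\psi_1,\psi_2,\psi_3)$ is $\psi_0$ times a point of the sphere. So
$\psi'-\psi^2$ is at least $\psi_0$ times the value of
\eqref{eq:sphere} at that point. For large $K$ we conclude that
\begin{equation}\label{eq:positive}
\Psi^\infty\geq|A-X|^2+c\dist(L',\{P_1,P_2\})^2
\quad\text{if }L'\in\cG_V.
\end{equation}
At the two planes $\Psi^\infty$ vanishes, and so does its full
derivative. Indeed, \eqref{eq:positive} shows this in the directions
in which $L'$ stays complex. In the directions normal to $\cG_V$ it
follows from \eqref{eq:Psi}, since the variation of $e\wedge f$ then
has type $(2,0)+(0,2)$ and is annihilated by all $(1,1)$-forms.

We return to the sequence. In the coordinates $(x_0,v_1^j,v_2^j)$, the
value and derivative of an $m$-form at $\Pi_i$ are given by its
monomials with at most one factor from $dv_i^j$. As $x_0$ has only
$m-3$ components, these two sets of monomials are disjoint. The
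function $\nabla^Lb_{1j}\cdot\nabla^Lb_{2j}$ vanishes at $\Pi_i$, and
its derivative there involves only the variation of $db_{ij}|_L$. We
can therefore choose $\alpha_j\to\alpha_j^\infty$ with the same value
and derivative as this function at both planes. Then $\Psi$ and its
derivative vanish at $\Pi_1$ and $\Pi_2$.

Suppose that the lemma fails for these forms. Along a subsequence
there are planes $L$, say with $|L-P_1|\leq|L-P_2|$, that violate the
inequality with $c\to0$ and $C\to\infty$. Since
$\Psi\geq\frac12|\nabla^La|^2-O(1)$, the gradients $\nabla^La$ are
bounded, and so $\varphi(L)\to1$. By Lemma~\ref{lem:complex} and
\eqref{eq:positive} we get $\tau\to0$. Then $\Psi=O(\tau^2)$, which
forces
$$ 1-\varphi(L)=o(\tau^2),\qquad 1-\varphi(\Pi_1)=o(\tau^2). $$
Apply Lemma~\ref{lem:complex} to the $(m+2)$-plane $V_1=\{b_1=0\}$. It
contains $\Pi_1$, and $\|w_{V_1}|_L\|\leq C\xi\tau$. So $L$ and
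$\Pi_1$ are both within $o(\tau)$ of $\cG_{V_1}$, which converges
smoothly to $\cG_V$. The difference between $L$ and $\Pi_1$ in the
variables $(L',A_1,\dots,A_q)$, divided by $\tau$, thus subconverges
to a nonzero vector whose first component is tangent to $\cG_V$. By
\eqref{eq:positive} the Hessian of $\sum_j\Psi_j^\infty$ is positive
on this vector. Hence $\Psi(L)/\tau^2$ has a positive limit, which is
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Since $b_1,b_2$ are linear,
$$ \int\nabla^Lb_1\cdot\nabla^Lb_2=Q(b_1,b_2)+m\int b_1\cdot b_2. $$
Lemma~\ref{lem:slice}(1) gives $Q(b_1,b_2)=Q(a,a)+O(\sqrt\delta)$. On
$F_1$, the function $b_1$ is linear in $v_1$, while $b_2$ is a linear
function of $p_1$ up to $O(\varrho)$. The same holds on $F_2$ with the
indices exchanged. So $\int b_1\cdot b_2=O(\cD)$ by \eqref{eq:orth}.

Now integrate the inequality of Lemma~\ref{lem:pointwise}, using
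Lemma~\ref{lem:forms}(2) and \eqref{eq:dist}:
$$ c\int\tau^2\leq Q(a,a)+C\sqrt\delta+C\sqrt{\cD\cE}+o(\cE). $$
By the first part of Lemma~\ref{lem:dist} this implies
$$ c\,\cE\leq Q(a,a)+C\big(\xi^{-2}\delta+\sqrt\delta\big). $$
Together with Lemma~\ref{lem:forms}(1), this is the required estimate.
\end{proof}

\section{Decay and uniqueness}\label{sec:decay}

Define $\cA=h+C_0\oW$, for a large constant $C_0$. This function is
locally Lipschitz. By Lemma~\ref{lem:height}(1) and
Proposition~\ref{prop:excess}, at sufficiently close scales
\begin{equation}\label{eq:A}
\xi^2+\oW\leq\cA\leq C(\xi^2+D).
\end{equation}
Let $\gamma=(1-\beta)/2$.

\begin{prop}\label{prop:decay}
There are $\eps,C>0$ such that at almost every $\eps$-close scale
$$ \sqrt D\leq-C\frac{d}{ds}\big(\cA^\gamma+\oW^{\gamma}\big). $$
\end{prop}

\begin{proof}
Let $\eps_0$ be the constant in Proposition~\ref{prop:gap}. Suppose
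that $h$ is differentiable at $s$, and let $V$ realize $h(s)$. Then
$h'=h_V'$ at $s$, and $g_V\leq C(\xi^2+D)$. We claim that
\begin{equation}\label{eq:h}
-h'\geq c\,\xi^2W(s+5)^\beta-CD-C\xi^2\sqrt D.
\end{equation}
If $D>\eps_0\xi^2$, this follows from Lemma~\ref{lem:height}(2).
Otherwise, for almost every $t\in(s-1,s+1)$,
$$ Q_t(w_V,w_V)\geq c\,\xi^2W(s+5)^\beta-C\delta_t
-C\xi^2\sqrt{\delta_t}. $$
For $\delta_t\leq\eps_0\xi^2$ this is Proposition~\ref{prop:gap}. For
the other $t$ it holds because
$Q_t(w_V,w_V)\geq-C\xi^2\bM(Z_t)\geq-C\delta_t$. Integrating against
$\eta(t-s)$, and using Lemma~\ref{lem:height}(3) and \eqref{eq:slice},
we obtain \eqref{eq:h}.

Since $\beta>1/2$, \eqref{eq:W} allows us to replace $W(s+5)$ by $\oW$
in \eqref{eq:h}. For large $C_0$ it follows, using \eqref{eq:A}, that
$$ -\cA'\geq c\,\xi^2\oW^\beta+D-C\xi^2\sqrt D
\geq c\,\cA\,\oW^\beta-C\cA\sqrt D. $$
As $\cA\geq\oW$ and $\beta+\gamma=1-\gamma$, we get
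$$ -(\cA^\gamma)'\geq c\,\oW^{1-\gamma}-C\cA^\gamma\sqrt D. $$
On the other hand $-(\oW^\gamma)'=\gamma D\,\oW^{\gamma-1}$, and
$2\sqrt D\leq\oW^{1-\gamma}+D\,\oW^{\gamma-1}$. Therefore
$$ \sqrt D\leq-C\big(\cA^\gamma+\oW^\gamma\big)'+C\cA^\gamma\sqrt D. $$
By \eqref{eq:A}, the last term can be absorbed if $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $s_l\to\infty$ with $T_{s_l}\to\bC$. Then $\cA(s_l)\to0$. Let
$\eps$ be as in Proposition~\ref{prop:decay}, and for large $l$ let
$[s_l,s_l^*)$ be the maximal interval of $\eps$-close scales starting
at $s_l$. For $s$ in this interval, \eqref{eq:drift},
Proposition~\ref{prop:decay} and \eqref{eq:A} give
$$ \mathbf d(T_s,\bC)\leq\mathbf d(T_{s_l},\bC)+C\cA(s_l)^\gamma. $$
The right side tends to zero as $l\to\infty$. Once it is less than
$\eps/2$, continuity forces $s_l^*=\infty$. Hence
$\mathbf d(T_s,\bC)\to0$ as $s\to\infty$, and so every tangent cone at
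$p$ equals $\bC$.
\end{proof}

\end{document}
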